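\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gv}{\mathbf{g}}
\newcommand{\tr}{\mathsf{T}}

\title{Recognizing Weakly Chordal Graphs in Truly Subcubic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{hole} is an induced cycle on at least five vertices. A graph is \emph{weakly chordal} if neither it nor its complement contains a hole. We study the time needed to recognize weakly chordal graphs with $n$ vertices and $m$ edges. Algorithms running in time $O(n+m^2)$, which is $\Theta(n^4)$ on dense graphs, have been known since 2000, and to our knowledge this bound has not been improved.

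We give a randomized algorithm with one-sided error that runs in time $n^{\omega+1/2+o(1)}=O(n^{2.872})$, where $\omega$ is the exponent of matrix multiplication.

The algorithm builds on the graph pattern polynomials of Bl\"aser, Komarath and Sreenivasaiah, who detect induced patterns of fixed size by cancelling the expensive terms of a polynomial modulo two. We extend this idea to holes of all lengths at once, using a power series built from patterns of treewidth two. We obtain:
\begin{enumerate}
\item An algebraic characterization. In a weakly chordal graph, all fourth derivatives of the series vanish modulo four. A hole of any length violates this.
\item An algorithm with running time $L\cdot n^{\omega+o(1)}$ that distinguishes weakly chordal graphs from graphs with a hole on at most $L$ vertices.
\item An algorithm with running time $n^{\omega+1/2+o(1)}$ that distinguishes weakly chordal graphs from graphs with a hole on more than $\sqrt n$ vertices.
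\end{enumerate}
\end{abstract}

\section{Introduction}

The \emph{weakly chordal recognition problem} asks whether a simple undirected graph $G$ is free of holes and antiholes. Here a hole is an induced cycle on at least five vertices, and an antihole is the complement of a hole. Weakly chordal graphs were introduced by Hayward \cite{Hay85}, who proved that they are perfect. They include the chordal graphs, the chordal bipartite graphs, the permutation graphs, and the complements of all of these. We study the time complexity of recognizing them on the Word-RAM.

The direct algorithm takes time $O(n^5)$. Spinrad \cite{Spi91} reduced this to $O(n^{2+\omega})$, and Spinrad and Sritharan \cite{SS95} reduced it to $O(n^2m)$. In 2000, Hayward, Spinrad and Sritharan \cite{HSS07} obtained an $O(n+m^2)$ time algorithm. Berry, Bordat and Heggernes \cite{BBH00} reached the same bound through separators, and Nikolopoulos and Palios \cite{NP07} reached it by searching for holes and antiholes directly. All of these algorithms take time $\Omega(n^4)$ in the worst case. This leaves the question of whether the quartic bound can be beaten, and in particular whether cubic or subcubic time is enough.

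Algebraic methods are much faster for the shortest holes. Bl\"aser, Komarath and Sreenivasaiah \cite{BKS18} attach to a pattern a polynomial whose monomials are its induced copies. They show that the densest terms of this polynomial can disappear modulo two, and they recover what remains from homomorphism polynomials of sparser patterns. For five-vertex holes this gives the following.

\begin{theorem}[\cite{BKS18}]\label{thm:bks}
An induced $C_5$, and also an induced five-vertex path $P_5$, can be detected in randomized time $n^{\omega+o(1)}$.
\end{theorem}

One cannot simply repeat this for every length. Detecting an induced cycle on exactly $k$ vertices is at least as hard as detecting a clique on $3k/4-O(1)$ vertices \cite{DV22}. A fast algorithm must use the freedom to report a hole or antihole of \emph{any} length.

\subsection*{Our Results}

We answer the question above.

\medskip\noindent\textbf{Theorem~\ref{thm:main}.}
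\emph{There is a randomized algorithm running in time $n^{\omega+1/2+o(1)}$ that accepts every weakly chordal graph and rejects every other graph with probability at least $9/10$.}
\medskip

Since $\omega<2.372$ \cite{ADV25}, the running time is $O(n^{2.872})$. Even with schoolbook matrix multiplication it is $n^{3.5+o(1)}$. No complexity assumption is involved.

The main step is an identity. For each vertex $p$ of $G$ we define the \emph{hole series} $\beta^G_p$, a power series with integer coefficients and one variable for each vertex.

\medskip\noindent\textbf{Theorem~\ref{thm:tame}.}
\emph{If $G$ is weakly chordal, then for every vertex $p$, all second derivatives of $\beta^G_p$ are divisible by $2$ and all fourth derivatives are divisible by $4$.}
\medskip

In contrast, a hole of length $\ell$ through $p$ contributes a multilinear monomial of degree $\ell-1$ with coefficient $2$ (Lemma~\ref{lem:hole}). We derive the following algorithms, each with one-sided error:
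\begin{itemize}
\item (Theorem~\ref{thm:short}) Weakly chordal graphs can be distinguished from graphs with a hole of length at most $L$ in time $L\cdot n^{\omega+o(1)}$.
\item (Theorem~\ref{thm:long}) Weakly chordal graphs can be distinguished from graphs with a hole of length more than $\max\{10,\sqrt n\}$ in time $n^{\omega+1/2+o(1)}$.
\item (Corollary~\ref{cor:hh}) Graphs with no hole and no induced house can be recognized in time $n^{\omega+1/2+o(1)}$. Ho\`ang and Sritharan \cite{HS01} gave an $O(n^3)$ time algorithm for this problem.
\end{itemize}

\subsection*{Technique}

The identity behind Theorem~\ref{thm:bks} can be read as a count, modulo two, of pentagons with non-crossing chords. We extend this count to polygons of every size. The patterns involved have treewidth two, and their generating function is the solution of one matrix equation. The count no longer isolates induced cycles. However, it is odd on a hole and it cancels on weakly chordal graphs, which is all that recognition requires.

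In \cite{BKS18}, homomorphisms that repeat a vertex are discarded by multilinear term detection. For a hole of length $L$ this would cost $2^{\Theta(L)}$. We keep these homomorphisms and prove that their contribution is destroyed by four differentiations modulo four. The proof adds edges to the graph until it is complete. It shows that adding a suitable edge has the same effect on the series as adding a new vertex whose weight has degree at least two. This gain in degree drives an induction.

Long holes are hit twice by a small random set of vertices. For each sampled pair we test that certain connected sets are nested.

\subsection*{Other related work}

Counting induced patterns modulo a small integer was used for four-vertex patterns by Vassilevska Williams, Wang, Williams and Yu \cite{WWWY15}, before the framework of \cite{BKS18}. Kratsch and Spinrad \cite{KS06} applied matrix multiplication to several graph recognition problems. Nogler, Totschnig and Vassilevska Williams \cite{NTV26} recently brought asteroidal triples and related problems down to matrix multiplication time.

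Several of our ingredients are known. Our matrix equation is a formal version of Dempster's covariance selection problem \cite{Dem72}, and Lemma~\ref{lem:glue} is the decomposition formula for Gaussian graphical models \cite{Lau96}. The structural facts we use are from \cite{Hay85,HHM89,SS95}. The connected sets in Section~\ref{sec:long} are those that define the edge separators of \cite{BBH00}. Hitting long paths with a random sample goes back at least to Ullman and Yannakakis \cite{UY91}. We claim no novelty for the two subroutines in Section~\ref{sec:prelim}.

\section{Preliminaries}\label{sec:prelim}

We write $N(v)$ and $N[v]$ for the open and closed neighbourhoods of $v$, and $\overline G$ for the complement of $G$. A set $X$ is \emph{co-connected} if $\overline G[X]$ is connected. A vertex is \emph{complete} to $X$ if it is adjacent to every vertex of $X$. Weakly chordal graphs are closed under complements and induced subgraphs.

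Two non-adjacent vertices $u,v$ form a \emph{two-pair} if every induced path between them has exactly two edges. In that case $u$ and $v$ lie in different components of $G-(N(u)\cap N(v))$.

\begin{theorem}[\cite{HHM89,SS95}]\label{thm:twopair}
Every weakly chordal graph that is not complete has a two-pair. If $\{u,v\}$ is a two-pair of a weakly chordal graph $G$, then $G+uv$ is weakly chordal.
\end{theorem}

\begin{theorem}[\cite{Hay85}]\label{thm:hayward}
Let $X$ be a co-connected, inclusion-minimal vertex cutset of a weakly chordal graph $G$. Then every component of $G-X$ contains a vertex that is complete to $X$.
\end{theorem}

Two $n\times n$ matrices with $b$-bit integer entries can be multiplied in time $b^{1+o(1)}n^{\omega+o(1)}$. As usual, a bound $n^{c+o(1)}$ means that time $O(n^{c+\varepsilon})$ is achievable for every $\varepsilon>0$.

Let $F$ be a graph and $W$ an ordered set of its vertices. For $c\in W$, let $X_c$ be the component containing $c$ in the subgraph induced by $c$ and the vertices of $W$ before it. The \emph{parent} of $c$ is the first vertex after $c$ that has a neighbour in $X_c$, if there is one. This defines the \emph{elimination forest} of $F$ on $W$. If $ab$ is an edge and $a$ comes before $b$, then $b$ is an ancestor of $a$. Indeed, the parent $a'$ of $a$ comes no later than $b$, and $X_{a'}\supseteq X_a$, so the argument can be repeated until $b$ is reached.

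The next two lemmas use standard methods. Their proofs are in the appendix.

\begin{lemma}\label{lem:online}
Suppose that, for every $d\le L$, two polynomials of degree less than $d$ whose coefficients are $n\times n$ matrices over a given ring can be multiplied in time $O(dT)$. Suppose that matrices $P_j,Q_j$ can be computed in time $O(T)$ from $\sum_{i+i'=j-1}P_iQ_{i'}$. Then all $P_j,Q_j$ with $j<L$ can be computed in time $O(LT\log L)$.
\end{lemma}

\begin{lemma}\label{lem:batch}
Given an $n$-vertex graph $F$ and $q$ ordered vertex sets $W_1,\dots,W_q$, one can compute
\begin{enumerate}
\item the components of all $F[W_i]$ in time $(q+n)\,n^{\omega-1+o(1)}$, and
\item the elimination forests of $F$ on all $W_i$ in time $(q+n)\,n^{(\omega+1)/2+o(1)}$.
\end{enumerate}
\end{lemma}

\section{A Motivating Example: Holes on Five Vertices}

This section is informal and is not used in the proofs. Give each vertex $v$ of $G$ a variable $y_v$. Let $N_H$ be the sum, over all copies of $H$ in $G$, of the product of the variables of the copy. Let $I_H$ be the same sum over induced copies. The algorithm of \cite{BKS18} for $C_5$ rests on the identity
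\[
I_{C_5}\equiv N_{C_5}+N_{\mathrm{house}}+N_{\mathrm{gem}}\pmod 2 .
\]
The house is a pentagon with one chord, and the gem is a pentagon with two chords that share an end. So the right side counts pentagons together with a set of non-crossing chords. Every pattern with crossing chords has cancelled.

For longer cycles, the polynomial $I_{C_k}$ retains dense terms. We therefore start from the other side of the identity and count $k$-gons with non-crossing chords. A hole has exactly one such spanning configuration. Other graphs can have an odd number too. For example, $\overline{C_6}$ has fifteen. But $\overline{C_6}$ is an antihole, so this does no harm.

These configurations satisfy a simple recursion. Let $B_{ab}$ be a signed sum of the configurations that can be drawn on one side of the edge $ab$. Let $\Gamma_{ab}$ be the sum over paths from $a$ to $b$ in which every edge carries such a configuration. Then $\Gamma=B+BYB+BYBYB+\cdots$, where $Y$ is the diagonal matrix of the variables. A configuration on $ab$ is either empty or, with a minus sign, a path with at least two edges. Hence $B_{ab}=1-(\Gamma_{ab}-B_{ab})$, which says that $\Gamma_{ab}=1$ on every edge. On non-edges we have $B_{ab}=0$. We take these conditions as our definition. Closed configurations through $p$ then appear in $B_{pp}$, once in each direction, which is why the modulus becomes four.

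\section{The hole series}

We work with formal power series over $\ZZ$ in finitely many variables. Let $\mm$ be the ideal of series with constant term zero. Each vertex $v$ has a \emph{weight} $y_v\in\mm$, and $Y$ is the diagonal matrix of the weights on whichever index set is in use. We write $M[W]$ for a principal submatrix. Matrices with different index sets are added after padding with zeros.

For a symmetric matrix $\Gamma$, define the symmetric matrix
\[
\Lambda(\Gamma)=(I+\Gamma Y)^{-1}\Gamma=\Gamma-\Gamma Y\Gamma+\Gamma Y\Gamma Y\Gamma-\cdots .
\]
The equation $B=\Lambda(\Gamma)$ is equivalent to $\Gamma-B=BY\Gamma$, and also to $\Gamma=B+BYB+BYBYB+\cdots$. Thus $\Lambda$ is a bijection on symmetric matrices.

The last equation says that $\Gamma_{ab}$ is a sum over \emph{walks} $a=x_0,x_1,\dots,x_j=b$ with $j\ge1$, where repetitions are allowed. The value of a walk is $\prod_{i=1}^{j}B_{x_{i-1}x_i}\prod_{i=1}^{j-1}y_{x_i}$, and its \emph{interior} is $x_1,\dots,x_{j-1}$. Cutting each walk at its interior visits to a set $W$ shows that, for $a,b\in W$,
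\begin{equation}\label{eq:elim}
\Lambda(\Gamma[W])_{ab}=\text{the sum of the walks from $a$ to $b$ whose interior avoids $W$.}
\end{equation}

\begin{lemma}\label{lem:glue}
Let $V=V_1\cup V_2$ and $T=V_1\cap V_2$.
\begin{enumerate}
\item If $\Gamma$ is symmetric on $V$ and $\Lambda(\Gamma)$ vanishes between $V_1\setminus T$ and $V_2\setminus T$, then
$\Lambda(\Gamma)=\Lambda(\Gamma[V_1])+\Lambda(\Gamma[V_2])-\Lambda(\Gamma[T])$.
\item If $\Gamma_1,\Gamma_2$ are symmetric on $V_1,V_2$ and agree on $T$, then the matrix $\Gamma$ defined by $\Lambda(\Gamma)=\Lambda(\Gamma_1)+\Lambda(\Gamma_2)-\Lambda(\Gamma_1[T])$ satisfies $\Gamma[V_1]=\Gamma_1$ and $\Gamma[V_2]=\Gamma_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
In both parts, $B=\Lambda(\Gamma)$ vanishes between $V_1\setminus T$ and $V_2\setminus T$. Let $E_i$ be the matrix on $T$ that sums the walks whose interior is non-empty and lies in $V_i\setminus T$. By \eqref{eq:elim},
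\[
\Lambda(\Gamma[V_1])=B[V_1]+E_2,\qquad \Lambda(\Gamma[V_2])=B[V_2]+E_1,\qquad \Lambda(\Gamma[T])=B[T]+E_1+E_2 .
\]
Part~1 follows, since $B=B[V_1]+B[V_2]-B[T]$.

For Part~2, put $B_i=\Lambda(\Gamma_i)$. The matrix $E_2$ uses only entries with an index in $V_2\setminus T$, and there $B$ agrees with $B_2$. Applying \eqref{eq:elim} to $\Gamma_2$ gives $\Lambda(\Gamma_2[T])=B_2[T]+E_2$. Therefore
\[
\Lambda(\Gamma[V_1])=B[V_1]+E_2=B_1+B_2[T]-\Lambda(\Gamma_2[T])+E_2=B_1 .
\]
So $\Gamma[V_1]=\Gamma_1$, and the other side is symmetric.
\end{proof}

The following function appears throughout:
\[
\mu(a,b)=\frac{a}{1+ab}=\sum_{j\ge0}(-1)^ja^{j+1}b^j .
\]
It is defined whenever $a\in\mm$ or $b\in\mm$. Note that $c=\mu(a,b)$ if and only if $a=\mu(c,-b)$.

\begin{lemma}\label{lem:apex}
Let $\Gamma$ be symmetric on a disjoint union $S\cup Q$, and suppose that all entries in the rows of $Q$ equal $1$. Put
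\[
\gv=(I+\Gamma[S]Y)^{-1}\one,\qquad \sigma=1-\one^\tr Y\gv,\qquad y_Q=\sum_{x\in Q}y_x .
\]
Then $\Delta_Q=\Lambda(\Gamma)-\Lambda(\Gamma[S])$ equals $-\mu(y_Q,\sigma)\,\gv\gv^\tr$ on $S\times S$, and every entry of $\Delta_Q$ on $Q\times Q$ equals $\mu(\sigma,y_Q)$.
\end{lemma}
\begin{proof}
Let $B_S=\Lambda(\Gamma[S])$ and $\kappa=1/(1+\sigma y_Q)$. Define a symmetric matrix $B$ as follows. It is $B_S-y_Q\kappa\,\gv\gv^\tr$ on $S\times S$, every column of its $S\times Q$ block is $\kappa\gv$, and every entry of its $Q\times Q$ block is $\kappa\sigma$. We check that $(I+\Gamma Y)B=\Gamma$. Since $(I+\Gamma[S]Y)^{-1}=I-B_SY$, we have $\gv^\tr=\one^\tr-\one^\tr YB_S$. The $S\times S$ block, a column of the $S\times Q$ block, a row of the $Q\times S$ block and an entry of the $Q\times Q$ block of the product are, respectively,
\begin{align*}
&\Gamma[S]-y_Q\kappa\,\one\gv^\tr+y_Q\kappa\,\one\gv^\tr=\Gamma[S],\\
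&\kappa\one+y_Q\kappa\sigma\one=\one,\\
&\one^\tr YB_S-y_Q\kappa(1-\sigma)\gv^\tr+(1+y_Q)\kappa\gv^\tr=\one^\tr YB_S+\gv^\tr=\one^\tr,\\
&\kappa(1-\sigma)+(1+y_Q)\kappa\sigma=1 .\qedhere
\end{align*}
\end{proof}

\begin{definition}\label{def:series}
The \emph{completion} of a graph $G$ with weights in $\mm$ is the pair of symmetric matrices $(\Gamma,B)$ on $V(G)$ such that $B=\Lambda(\Gamma)$ and
\[
\Gamma_{ab}=1\ \text{ if $a=b$ or $ab\in E(G)$},\qquad B_{ab}=0\ \text{ otherwise.}
\]
When the weights are distinct variables, the \emph{hole series} at $p$ is $\beta^G_p=B_{pp}$.
\end{definition}

The completion exists and is unique. At each position, one of $\Gamma$ and $B$ is prescribed, and the equation $\Gamma-B=BY\Gamma$ determines their difference in degree $j$ from the terms of lower degree. The transposed pair solves the same system, so the solution is symmetric.

Three consequences will be used. First, substituting elements of $\mm$ for the variables turns a completion into a completion. Second, if a vertex has weight zero, then deleting its row and column gives the completion of the graph without that vertex. Third, $B_{ab}$ has constant term $1$ on every edge.

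\begin{lemma}\label{lem:hole}
If $Z$ is a hole of $G$ through $p$, then the coefficient of $\prod_{x\in V(Z)\setminus\{p\}}y_x$ in $\beta^G_p$ is $2$.
\end{lemma}
\begin{proof}
Set $y_p$ and all variables outside $Z$ to zero. We may then assume that $G=Z$. Let $a,b$ be the neighbours of $p$ and let $S=\{a,b\}$. Lemma~\ref{lem:glue}(1), with $V_1=V(Z)\setminus\{p\}$ and $V_2=S\cup\{p\}$, gives $B_{pp}=\Lambda(\Gamma[S\cup\{p\}])_{pp}$. By Lemma~\ref{lem:apex}, this is
\[
\mu(\sigma,0)=\sigma=1-(y_a+y_b)+(y_a^2+y_b^2+2\Gamma_{ab}\,y_ay_b)-\cdots ,
\]
where each omitted term has degree at least three in $y_a,y_b$ and so is not multilinear.

Every walk from $a$ to $b$ with non-zero value stays in the path $Z-p$, and hence visits all inner vertices of that path. The path itself is the only such walk with no further interior visits. So the product of the variables of the inner vertices has coefficient $1$ in $\Gamma_{ab}$.
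\end{proof}

\section{Cancellation in weakly chordal graphs}

In this section we prove that the hole series of a weakly chordal graph has the following property.

\begin{definition}
A power series over $\ZZ$ is \emph{tame} if all its partial derivatives of order two are divisible by $2$ and all those of order four are divisible by $4$. The variables in a derivative may repeat. A series is \emph{$N$-tame} if its terms of degree at most $N$ form a tame polynomial.
\end{definition}

A series is tame if and only if each of its terms is tame. Hence tameness and $N$-tameness are preserved by sums, differences and limits. Every series is $1$-tame. Products of tame series need not be tame, as $y_1y_2$ shows, but compositions are.

We call a substitution $F(g_1,\dots,g_k)$ \emph{admissible} if, for each $d$, only finitely many terms of $F$ have degree at most $d$ in the arguments that lie in $\mm$. All substitutions below are admissible.

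\begin{lemma}\label{lem:compose}
\begin{enumerate}
\item The series $\mu$ is tame.
\item If $F$ is tame and $g_1,\dots,g_k$ are $N$-tame, then $F(g_1,\dots,g_k)$ is $N$-tame.
\item Let $\Phi(y_u,y_v,z)$ be tame, and suppose that each of its terms has positive degree in $y_u,y_v$. If $g$ is $(N-1)$-tame, then $\Phi(y_u,y_v,g)$ is $N$-tame.
\end{enumerate}
\end{lemma}
\begin{proof}
\begin{enumerate}
\item Consider $a^{j+1}b^j$. Two derivatives in one variable give an even factor, and the mixed second derivative gives $(j+1)j$. A fourth derivative of type $(4,0)$, $(0,4)$ or $(1,3)$ gives a product of four consecutive integers. Type $(2,2)$ gives two even factors. Type $(3,1)$ gives $(j+1)(j-1)j^2$, which is divisible by $4$ for either parity of $j$.

\item Truncating the $g_i$ at degree $N$ does not change the result up to degree $N$, so assume that they are tame. Derivatives of order three of a tame series are even. By the chain rule, a derivative of order $d$ of $F(g_1,\dots,g_k)$ is a sum of products, each associated with a partition of the $d$ differentiations. For a partition with $t$ blocks, the product consists of a derivative of $F$ of order $t$ and, for each block, the corresponding derivative of some $g_i$.

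If $d=2$, one of these factors has order two, and so it is even. If $d=4$ and $t\in\{1,4\}$, one factor has order four. If $d=4$ and $t\in\{2,3\}$, the derivative of $F$ is even, and some block has size two or three and gives a second even factor.

\item Truncating $g$ at degree $N-1$ changes $\Phi(y_u,y_v,g)$ only in degrees above $N$. Now apply Part~2.\qedhere
\end{enumerate}
\end{proof}

For the next two lemmas, fix a graph $G$ with vertex set $V$ and a two-pair $\{u,v\}$. Put $S=N(u)\cap N(v)$. Let $G^w$ be obtained from $G$ by adding a vertex $w$ whose neighbourhood is $S$.

\begin{lemma}\label{lem:gw}
If $G$ is weakly chordal, then so is $G^w$.
\end{lemma}
\begin{proof}
Suppose that $w$ lies in a hole or antihole $Z$. The vertices of $Z$ that are distinct from and non-adjacent to $w$ induce a connected graph, so they lie in one component of $G-S$. All other vertices of $Z-w$ lie in $S$. One of $u,v$ is in a different component of $G-S$. Replacing $w$ by that vertex gives a hole or antihole of $G$.
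\end{proof}

Define two series in three variables:
\[
\rho(y_u,y_v,z)=\mu(y_u+y_v,z)-\mu(y_u,z)-\mu(y_v,z),\qquad
\Omega(y_u,y_v,z)=\mu\bigl(\rho(y_u,y_v,z),-z\bigr).
\]
Both are tame by Lemma~\ref{lem:compose}. The linear terms of $\rho$ cancel, so every term of $\rho$ and of $\Omega$ has degree at least two in $y_u,y_v$. In every term, the degree in $z$ is smaller than the degree in $y_u,y_v$. Hence any series may be substituted for $z$.

The next lemma exchanges the new edge $uv$ for the new vertex $w$.

\begin{lemma}\label{lem:exchange}
Give the vertices of $G$ their variables as weights, and give $w$ a weight $\zeta\in\mm$. Let $(\Gamma,B)$ be the completion of $G^w$, and put $\sigma=\mu(B_{ww},-\zeta)$. If $\zeta=\Omega(y_u,y_v,\sigma)$, then
\[
\beta^{G+uv}_p=
\begin{cases}
B_{pp}+\mu(\sigma,y_u+y_v)-\mu(\sigma,y_p)&\text{if }p\in\{u,v\},\\
B_{pp}&\text{if }p\in V\setminus\{u,v\}.
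\end{cases}
\]
\end{lemma}
\begin{proof}
Let $Q$ be one of $\{w\}$, $\{u\}$, $\{v\}$, $\{u,v\}$. Let $\Gamma_Q$ be the matrix on $S\cup Q$ obtained by bordering $\Gamma[S]$ with ones, and put $\Delta_Q=\Lambda(\Gamma_Q)-\Lambda(\Gamma[S])$. For the three singletons, $\Gamma_Q=\Gamma[S\cup Q]$.

Lemma~\ref{lem:glue}(1), applied to $V$ and $S\cup\{w\}$, gives $B=\Lambda(\Gamma[V])+\Delta_{\{w\}}$. In particular, $B_{ww}$ is the entry of $\Delta_{\{w\}}$ at $w$. By Lemma~\ref{lem:apex} and the inversion rule for $\mu$, our $\sigma$ is therefore the $\sigma$ of that lemma. The hypothesis on $\zeta$ then reads
\begin{equation}\label{eq:match}
\mu(\zeta,\sigma)=\mu(y_u+y_v,\sigma)-\mu(y_u,\sigma)-\mu(y_v,\sigma).
\end{equation}
Define the following matrix on $V$:
\[
B'=\Lambda(\Gamma[V])+\Delta_{\{u,v\}}-\Delta_{\{u\}}-\Delta_{\{v\}}
=B-\Delta_{\{w\}}+\Delta_{\{u,v\}}-\Delta_{\{u\}}-\Delta_{\{v\}} .
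\]
We claim that $(\Lambda^{-1}(B'),B')$ is the completion of $G+uv$.

By Lemma~\ref{lem:apex} and \eqref{eq:match}, the four corrections to $B$ cancel on $S\times S$. Every other position in $V\times V$ that they affect is a diagonal position or an edge of $G+uv$. Hence $B'$ vanishes on the non-edges of $G+uv$.

Let $A$ be the component of $G-S$ that contains $u$, and let $A'=V\setminus(S\cup A)$. Then $v\in A'$. The matrix $\Lambda(\Gamma[V])=B-\Delta_{\{w\}}$ vanishes between $A$ and $A'$. Expanding it by Lemma~\ref{lem:glue}(1) gives
\[
B'=\Bigl(\Lambda(\Gamma[S\cup A])+\Lambda(\Gamma_{\{u,v\}})-\Lambda(\Gamma_{\{u\}})\Bigr)+\Lambda(\Gamma[S\cup A'])-\Lambda(\Gamma_{\{v\}}).
\]
Apply Lemma~\ref{lem:glue}(2) twice, first along $S\cup\{u\}$ and then along $S\cup\{v\}$. It follows that $\Lambda^{-1}(B')$ extends each of $\Gamma[S\cup A]$, $\Gamma_{\{u,v\}}$ and $\Gamma[S\cup A']$. So it equals $1$ on the diagonal and on all edges of $G+uv$.

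This proves the claim. The diagonal of $B'$ is given by Lemma~\ref{lem:apex}.
\end{proof}

\begin{theorem}\label{thm:tame}
If $G$ is weakly chordal, then $\beta^G_p$ is tame for every vertex $p$.
\end{theorem}
\begin{proof}
We show by induction on $N$ that all hole series of all weakly chordal graphs are $N$-tame. This is trivial for $N=1$. Let $N\ge2$ and assume the statement for $N-1$.

Let $G$ be weakly chordal with a two-pair $\{u,v\}$. We first prove that
\begin{equation}\label{eq:step}
\beta^{G+uv}_p-\beta^G_p\quad\text{is $N$-tame for every $p\in V(G)$.}
\end{equation}
Let $f_p(y,z)$ be the hole series of $G^w$ at $p$, where $z$ is the variable of $w$. By Lemma~\ref{lem:gw} and the induction hypothesis, all the $f_p$, including $f_w$, are $(N-1)$-tame. By Lemma~\ref{lem:compose}, so is $s(y,z)=\mu(f_w(y,z),-z)$. Define
\[
\zeta_0=0,\qquad \zeta_{j+1}=\Omega\bigl(y_u,y_v,s(y,\zeta_j)\bigr).
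\]
Every $\zeta_j$ lies in $\mm^2$. If $\zeta_j$ is $N$-tame, then $s(y,\zeta_j)$ is $(N-1)$-tame, by Lemma~\ref{lem:compose}(2) applied to the truncation of $s$. Hence $\zeta_{j+1}$ is $N$-tame by Lemma~\ref{lem:compose}(3). Moreover, $\zeta_j-\zeta_{j-1}\in\mm^i$ implies $\zeta_{j+1}-\zeta_j\in\mm^{i+2}$.

The sequence therefore converges to an $N$-tame series $\zeta\in\mm^2$. The series $\sigma=s(y,\zeta)$ is $(N-1)$-tame and satisfies $\zeta=\Omega(y_u,y_v,\sigma)$. So Lemma~\ref{lem:exchange} applies. Since $\beta^G_p=f_p(y,0)$, the difference in \eqref{eq:step} equals
\[
f_p(y,\zeta)-f_p(y,0),
\]
plus $\mu(\sigma,y_u+y_v)-\mu(\sigma,y_p)$ if $p\in\{u,v\}$.

This extra term is $N$-tame by Lemma~\ref{lem:compose}(3). The displayed expression is obtained by substituting $\zeta$ into those terms of $f_p$ that contain $z$. The terms of degree at most $N-1$ are tame, so they give an $N$-tame series by Lemma~\ref{lem:compose}(2). The terms of degree at least $N$ contribute only in degrees above $N$, because $\zeta\in\mm^2$. This proves \eqref{eq:step}.

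By Theorem~\ref{thm:twopair}, we can reach a complete graph from any weakly chordal graph by repeatedly joining two-pairs, and all graphs on the way are weakly chordal. By Lemma~\ref{lem:apex} with $S=\emptyset$, every hole series of the complete graph equals $\mu(1,\sum_x y_x)$, which is tame. Applying \eqref{eq:step} at each step finishes the induction.
\end{proof}

A multilinear monomial of degree at least four with coefficient $2$ is not tame. Combining Theorem~\ref{thm:tame} with Lemma~\ref{lem:hole}, we get the following characterization.

\begin{corollary}
A graph $G$ is weakly chordal if and only if all hole series of $G$ and of $\overline G$ are tame.
\end{corollary}

\section{An algorithm for short holes}

We now evaluate a random fourth derivative of the hole series, one degree at a time.

\begin{theorem}\label{thm:short}
For $5\le L\le n$, there is a randomized algorithm running in time $L\cdot n^{\omega+o(1)}$ that accepts every weakly chordal graph and rejects, with probability at least $9/10$, every graph with a hole of length at most $L$.
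\end{theorem}
\begin{proof}
Let $e$ be the least integer with $2^e\ge10L$. Find by exhaustive search a monic polynomial $\pi$ of degree $e$ that is irreducible modulo $2$. Put
\[
R=(\ZZ/4\ZZ)[x]/(\pi),\qquad R'=R[\eta_1,\dots,\eta_4]/(\eta_1^2,\dots,\eta_4^2).
\]
Then $R/2R$ is the field with $2^e$ elements. For each vertex $v$, choose $c_v,r_{v,1},\dots,r_{v,4}\in R$ uniformly and independently, and set $\xi_v=c_v+\sum_ir_{v,i}\eta_i$.

Let $\Gamma_j$ and $B_j$ be the homogeneous parts of degree $j$ of the completion of $G$, evaluated at $y=\xi$. The algorithm computes them for all $j<L$. It rejects if the coefficient of $\eta_1\eta_2\eta_3\eta_4$ in some diagonal entry of some $B_j$ is non-zero.

\emph{Correctness.} Let $b(y)$ be the part of $\beta^G_p$ of degree $j$. Since $\eta_i^2=0$, the coefficient of $\eta_1\eta_2\eta_3\eta_4$ in $b(\xi)$ is
\begin{equation}\label{eq:coef}
\sum_{p_1,p_2,p_3,p_4}r_{p_1,1}\,r_{p_2,2}\,r_{p_3,3}\,r_{p_4,4}\;
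\frac{\partial^4b}{\partial y_{p_1}\partial y_{p_2}\partial y_{p_3}\partial y_{p_4}}(c).
\end{equation}
If $G$ is weakly chordal, this is zero by Theorem~\ref{thm:tame}.

Suppose that $p$ lies on a hole of length $\ell\le L$, and take $j=\ell-1$. View \eqref{eq:coef} as an integer polynomial in $c$ and $r$ of degree less than $L$. By Lemma~\ref{lem:hole}, it has a monomial with coefficient $2$. It therefore equals $g$ or $2g$ for an integer polynomial $g$ that is non-zero modulo $2$. If it evaluates to zero in $R$, then $g$ evaluates to zero in $R/2R$. By the Schwartz--Zippel lemma, this has probability at most $L/2^e\le1/10$.

\emph{Running time.} Both $\Gamma_0$ and $B_0$ equal the adjacency matrix plus the identity. For $j\ge1$, put
\[
M_j=\sum_{i+i'=j-1}B_i\,\mathrm{diag}(\xi)\,\Gamma_{i'} .
\]
On the diagonal and on edges, $\Gamma_j=0$ and $B_j=-M_j$. Elsewhere, $B_j=0$ and $\Gamma_j=M_j$.

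Consider a product of two polynomials of degree less than $d\le L$ whose coefficients are matrices over $R'$. Separate the sixteen monomials in the $\eta_i$, lift the coefficients to $\{0,1,2,3\}$, and apply Kronecker substitution to the two remaining variables. This reduces the product to a constant number of products of integer matrices with entries of $d\log^{O(1)}n$ bits, which take time $d\cdot n^{\omega+o(1)}$. Lemma~\ref{lem:online}, with $P_i=B_i\,\mathrm{diag}(\xi)$ and $Q_i=\Gamma_i$, gives the stated bound.
\end{proof}

Taking $L=n$ and running this algorithm on $G$ and $\overline G$ already recognizes weakly chordal graphs in time $n^{\omega+1+o(1)}$.

\section{An algorithm for long holes}\label{sec:long}

Fix a vertex $v$ and put $C_v=V(G)\setminus N[v]$. Let $h\in C_v$, and let $X\subseteq N(v)$ be non-empty. Consider the subgraph induced by the vertices of $C_v$ that are not complete to $X$. We define $D_X(h)$ to be its component containing $h$, or the empty set if $h$ is complete to $X$. We write $D_a(h)$ for $D_{\{a\}}(h)$. Thus a non-empty $D_a(h)$ is a component of $G-N[v]-N[a]$.

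For $a\in X$ we have $D_a(h)\subseteq D_X(h)$, with equality if and only if $a$ has no neighbour in $D_X(h)$.

\begin{lemma}\label{lem:max}
If $G$ is weakly chordal and $X$ is co-connected, then $D_X(h)=D_a(h)$ for some $a\in X$.
\end{lemma}
\begin{proof}
Let $D=D_X(h)$, and suppose that every vertex of $X$ has a neighbour in $D$. Then $X$ is a minimal cutset of $G[\{v\}\cup X\cup D]$, and $D$ is one of the resulting components. By Theorem~\ref{thm:hayward}, some vertex of $D$ is complete to $X$. This contradicts the definition of $D$.
\end{proof}

\paragraph{The nesting test.}
The input is $G$ and a set of vertices called \emph{hubs}. Fix a numbering of $V(G)$. For every ordered pair of hubs $(v,h)$ with $h\in C_v$, order the vertices $a\in N(v)$ by increasing $|D_a(h)|$, breaking ties by the numbering. Compute the elimination forest of $\overline G$ on this ordered set. Reject if some $c\in N(v)$ with $D_c(h)\ne\emptyset$ satisfies one of the following conditions.
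\begin{enumerate}
\item The parent of $c$ has a neighbour in $D_c(h)$.
\item For some hub $h'\in D_c(h)$, the vertex $c$ has different parents for $(v,h)$ and $(v,h')$. Having no parent counts as one possible value.
\end{enumerate}
The second condition is there only to limit the time spent on the first.

\begin{lemma}\label{lem:sound}
The nesting test accepts every weakly chordal graph.
\end{lemma}
\begin{proof}
Let $D=D_c(h)\neq\emptyset$. Let $X$ be the set $X_c$ from the definition of the elimination forest for $(v,h)$. It is co-connected and $c$ is its last vertex, so $D_c(h)$ has the largest size among the sets $D_a(h)$ with $a\in X$. By Lemma~\ref{lem:max}, $D=D_X(h)$.

Call $b\in N(v)\setminus X$ a \emph{candidate} if it has a non-neighbour in $X$. All candidates come after $c$, and the parent of $c$ is the first candidate. For a candidate $b$, the set $X\cup\{b\}$ is co-connected with last vertex $b$. Lemma~\ref{lem:max} gives
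\begin{equation}\label{eq:nest}
D\subseteq D_{X\cup\{b\}}(h)=D_b(h).
\end{equation}
So $b$ has no neighbour in $D$, and Condition~1 does not hold.

Now let $h'\in D$. Then $D_c(h')=D_X(h')=D$. For $a\in X$ we have $D_a(h')\subseteq D$. If equality holds, then $a$ has no neighbour in $D$, so also $D_a(h)=D$, and hence $a$ is no later than $c$ in the numbering. In either case, $a$ is no later than $c$ in the order for $(v,h')$. So $X$ is contained in the set $X_c$ for $(v,h')$. By symmetry, the two sets are equal, and they have the same candidates.

By \eqref{eq:nest}, $D_b(h')=D_b(h)$ for each candidate $b$. The candidates are therefore ordered in the same way for both pairs, and Condition~2 does not hold.
\end{proof}

\begin{lemma}\label{lem:complete}
If a hole contains two hubs at distance at least three along the hole, then the nesting test rejects.
\end{lemma}
\begin{proof}
Write the hole as $v,a,p_1,\dots,p_t,b$, where the hubs are $v$ and $h\in\{p_2,\dots,p_{t-1}\}$. Then
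\[
p_t\in D_a(h)\setminus D_b(h),\qquad p_1\in D_b(h)\setminus D_a(h).
\]
Since $ab$ is an edge of $\overline G$, one of $a,b$ is an ancestor of the other. If Condition~1 never holds, then each non-empty set $D_c(h)$ is contained in the corresponding set of the parent of $c$. It follows that one of $D_a(h)$ and $D_b(h)$ contains the other, a contradiction.
\end{proof}

\begin{theorem}\label{thm:long}
There is a randomized algorithm running in time $n^{\omega+1/2+o(1)}$ that accepts every weakly chordal graph and rejects, with probability at least $9/10$, every graph with a hole of length more than $\max\{10,\sqrt n\}$.
\end{theorem}
\begin{proof}
Draw $\lceil12\sqrt n\rceil$ hubs uniformly and independently, and run the nesting test. By Lemma~\ref{lem:sound}, weakly chordal graphs are accepted.

A hole of length $\ell>\max\{10,\sqrt n\}$ contains two arcs of $\lfloor\ell/2\rfloor-2\ge\sqrt n/4$ vertices each, at distance at least three from one another. The probability that one of the arcs contains no hub is at most $2\exp(-3)<1/10$. Otherwise the test rejects by Lemma~\ref{lem:complete}.

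For the running time, first compute the components of $G-N[v]-N[a]$ for all hubs $v$ and all $a\in N(v)$. There are $O(n^{3/2})$ such graphs, so Lemma~\ref{lem:batch}(1) takes time $n^{\omega+1/2+o(1)}$. Store the components with their sizes and vertex labels. There are $O(n)$ pairs of hubs. Their orders take time $O(n^2\log n)$ in total, and by Lemma~\ref{lem:batch}(2) their elimination forests take time $n^{(\omega+3)/2+o(1)}$. This is within the bound, since $\omega\ge2$.

When a triple $(v,c,D)$ with $D=D_c(h)$ is first encountered, store the parent of $c$ and check Condition~1 in time $O(|D|)$. On later encounters, only compare the parent with the stored one, and reject by Condition~2 if they differ. For fixed $v$ and $c$, the sets $D$ are disjoint. So all checks take time $O(n^{5/2})$.
\end{proof}

The two algorithms together give our main result.

\begin{theorem}\label{thm:main}
There is a randomized algorithm running in time $n^{\omega+1/2+o(1)}$ that accepts every weakly chordal graph and rejects every other graph with probability at least $9/10$.
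\end{theorem}
\begin{proof}
Assume that $n\ge10$, and let $L=\max\{10,\lceil\sqrt n\rceil\}$. Run the algorithms of Theorems~\ref{thm:short} and~\ref{thm:long} on both $G$ and $\overline G$, and accept if all four runs accept.

If $G$ is weakly chordal, then so is $\overline G$, and no run rejects. Otherwise $G$ or $\overline G$ has a hole. Whatever its length, one of the four runs rejects with probability at least $9/10$.
\end{proof}

\begin{corollary}\label{cor:hh}
Graphs with no hole and no induced house can be recognized in randomized time $n^{\omega+1/2+o(1)}$.
\end{corollary}
\begin{proof}
The house is $\overline{P_5}$. An antihole on five vertices is a hole, and every longer antihole contains an induced house. So the graphs in question are exactly the weakly chordal graphs whose complement has no induced $P_5$. Apply Theorems~\ref{thm:main} and~\ref{thm:bks}.
\end{proof}

\section{Discussion}

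We do not claim that the exponent $\omega+1/2$ is optimal. Holes of length $n^{o(1)}$ are already handled in time $n^{\omega+o(1)}$, and the bottleneck is holes of length about $\sqrt n$. For sparse graphs, the $O(n+m^2)$ time algorithms remain faster.

Our algorithm is randomized, and it decides membership without producing a hole or an antihole. Its analysis also needs both kinds of obstruction to be forbidden, so it does not recognize graphs that merely have no hole. It remains open whether these restrictions can be removed in subcubic time, and whether weakly chordal graphs can be recognized in time $n^{\omega+o(1)}$.

\appendix
\section{Omitted Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:online}]
This is on-line multiplication \cite{FS74,vdH02}. Partition the pairs $(i+1,i'+1)$ of positive integers into the squares $[d,2d)\times[qd,(q+1)d)$ with $q\ge1$ and their transposes with $q\ge2$, where $d$ ranges over the powers of two. The contribution of a square to all the sums is one product of matrix polynomials of degree less than $d$.

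Such a square uses indices $i,i'\le(q+1)d-2$, and it contributes only to sums with $i+i'\ge(q+1)d-2$. So its inputs are known by the time it is first needed. For each $d\le L$, only $O(L/d)$ squares are needed, and each takes time $O(dT)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:batch}]
Assume that $q\ge n$. We run Bor\r{u}vka's algorithm on all $q$ graphs together, for $O(\log n)$ rounds. In a round, label the current trees of each $F[W_i]$ by distinct strings of $O(\log n)$ bits. For every bit position and bit value, form the set $U$ of vertices whose tree has that value in that position. If $x$ and $x'$ are in different trees, then one of these sets contains $x'$ and is disjoint from the tree of $x$. It therefore suffices to find, for each of the $O(q\log n)$ sets $U$ and each vertex $x$, a suitable neighbour of $x$ in $U$.
\begin{enumerate}
\item For components, any neighbour will do. Such neighbours are the witnesses of the Boolean product of the adjacency matrix with the matrix of indicator vectors of the sets $U$. Witnesses for an $n\times n$ product can be found deterministically in time $n^{\omega+o(1)}$ \cite{AN96}. The total time is $q\,n^{\omega-1+o(1)}$.

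\item Order the edges of $F[W_i]$ lexicographically by the position of the later end and then that of the earlier end. The minimum spanning forest has the same components as $F$ on every prefix of $W_i$. It therefore determines the elimination forest, which can be extracted by union--find in near-linear time.

The lightest edge from $x$ to $U$ goes to the first neighbour of $x$ in $U$. We find first neighbours by the blocking method of \cite{KL05}. Cut each $U$ into at most $r$ consecutive blocks of at most $\lceil n/r\rceil$ vertices. Multiply the adjacency matrix by the indicator vectors of all blocks. For each $x$, scan the first block in which it has a neighbour. The total time is $(q\,r\,n^{\omega-1}+q\,n^2/r)\,n^{o(1)}$, and $r=\lceil n^{(3-\omega)/2}\rceil$ gives the claim.\qedhere
\end{enumerate}
\end{proof}

\end{document}
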